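\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\bD}{\mathbf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\sT}{\mathsf T}
\newcommand{\tV}{\tilde V}
\newcommand{\tM}{\tilde M}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Foliated rho invariants and coarse embeddings}
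\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the signature rho invariant of a measured foliated bundle
$\tM\times_\Gamma T$ is preserved by all leafwise homotopy equivalences,
provided that $\Gamma$ coarsely embeds into Hilbert space and almost every
isotropy group is torsion-free. No Baum--Connes assumption is made. When $T$
is a point, this proves the conjectures of Mathai and Weinberger for all
torsion-free coarsely embeddable groups, in particular for torsion-free linear
groups and exact groups. The main step shows that, for coarsely embeddable
groups, the signature of an invertible hermitian form over an algebraic crossed
product lies in the image of the maximal assembly map.
\end{abstract}

\tableofcontents

\section*{Introduction and main results}

Let $M$ be a closed oriented manifold of odd dimension. Twisting its signature
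operator by a representation of $\pi_1(M)$ changes the eta invariant by an
amount that is independent of the metric. Finite dimensional unitary
representations give the Atiyah--Patodi--Singer rho invariants \cite{APS}, and
the regular representation gives the Cheeger--Gromov invariant \cite{CG}.
Weinberger \cite{We} and Mathai \cite{Ma} conjectured that these numbers are
homotopy invariants when $\pi_1(M)$ is torsion-free. The general results in
this direction assume one of two isomorphism conjectures:
\begin{itemize}
\item bijectivity of the maximal Baum--Connes map, in the work of Keswani
\cite{Ke} and the later proofs in \cite{PS,HR2,BR};
\item the Borel conjecture or the $L$-theoretic Farrell--Jones conjecture; see
\cite{We,CW} and \cite[Theorem 1.48]{LR}.
\end{itemize}

Benameur and Piazza \cite{BP} defined a rho invariant for a foliated bundle
$\tM\times_\Gamma T$ with an invariant measure. They proved its invariance
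under \emph{special} homotopy equivalences, those induced by equivariant
fibrewise equivalences, when the isotropy is torsion-free and the maximal
Baum--Connes map with coefficients in $C(T)$ is bijective. They conjectured
that the restriction to special equivalences is unnecessary. Leafwise
equivalences were studied further in \cite{BR2}. The recent approach of
Benameur and Moulard \cite{BM} keeps a Baum--Connes assumption. As they point
out, the maximal version of this assumption excludes groups with property (T).
This leaves two questions:
\begin{enumerate}
\item Can the Baum--Connes assumption be removed?
\item Can arbitrary leafwise homotopy equivalences be allowed?
\end{enumerate}
We answer the second question for foliated bundles, and the first for all
groups that coarsely embed into Hilbert space. This class contains all exact
groups and all countable linear groups \cite{GHW}. In the following statement,
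$\rho_u$ is the rho invariant twisted by a homomorphism $u$ from $\Gamma$ to
the unitary group of a II$_1$ factor (Section \ref{sec:rho}).

\begin{main}\label{A}
Let $V$ be a compact measured foliated space with oriented leaves of odd
dimension, and let $\tV\to V$ be a principal covering with countable group
$\Gamma$. Assume one of the following.
\begin{itemize}
\item[(a)] $\Gamma$ is torsion-free and coarsely embeds into Hilbert space.
\item[(b)] $\Gamma$ coarsely embeds into Hilbert space,
$V=\tM\times_\Gamma T$ is a foliated bundle with $\tV=\tM\times T$, and almost
every point of $T$ has torsion-free isotropy group.
\item[(c)] The same as (b), with coarse embeddability replaced by rational
bijectivity of the maximal Baum--Connes map with coefficients in $C(T)$.
\end{itemize}
Let $f:V'\to V$ be any leafwise homotopy equivalence that preserves the
orientations and the transverse measures, and give $V'$ the covering $f^*\tV$.
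Then $\rho_u(V')=\rho_u(V)$ for every $u$. In particular, if the leaves of
$\tV$ are simply connected, the foliated rho invariants of $V$ and $V'$ in the
sense of \cite{BP} are equal.
\end{main}

Case (c) contains the theorem of \cite{BP} and proves their conjecture when one
of the two foliations is a foliated bundle. To my knowledge, cases (a) and (b)
are new even for a single leaf.

\begin{maincor}\label{B}
Let $M$ and $M'$ be closed connected manifolds of odd dimension that are
oriented homotopy equivalent.
\begin{enumerate}
\item If $\pi_1(M)$ is torsion-free and coarsely embeds into Hilbert space,
then $M$ and $M'$ have the same Cheeger--Gromov and Atiyah--Patodi--Singer rho
invariants.
\item For arbitrary $\pi_1(M)$, the Atiyah--Patodi--Singer invariant
$\rho_\alpha$ is the same for $M$ and $M'$ whenever the representation
$\alpha$ has torsion-free image.
\end{enumerate}
\end{maincor}

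Both statements are case (a), with $\Gamma=\pi_1(M)$ and with the linear group
$\Gamma=\alpha(\pi_1(M))$ respectively. Torsion-freeness is necessary in the
first statement in dimensions $4k+3\geq7$, by \cite{CW}.

The assembly map cannot be surjective in this generality, because of Kazhdan
projections. However, a homotopy equivalence produces a $K$-theory class of a
special kind. Let $B[\Gamma]$ be the algebraic crossed product of a
$\Gamma$-$C^*$-algebra $B$, let $B[\Gamma]^+$ be its unitization, and let
$B\rtimes\Gamma$ be the maximal crossed product. A \emph{form over $B$} is a
self-adjoint element $h\in GL_l(B[\Gamma]^+)$. Thus both $h$ and $h^{-1}$ have
finite support in $\Gamma$. If $h_\infty$ is the scalar part of $h$, we put
\[
[h]=[1_{(0,\infty)}(h)]-[1_{(0,\infty)}(h_\infty)]\in K_0(B\rtimes\Gamma),
\]
and we call such classes \emph{algebraic}.

\begin{main}\label{C}
Let $\Gamma$ be a countable group that coarsely embeds into Hilbert space, and
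let $B$ be a separable $\Gamma$-$C^*$-algebra. Every algebraic class in
$K_0(B\rtimes\Gamma)$ lies in the image of the maximal Baum--Connes map.
\end{main}

The proof tensors a form with a non-unitary homotopy action of $\Gamma$ on a
complex of paths of length at most $n$. The action is bounded independently of
$n$. The differential commutes with averages along the path up to an error that
tends to zero, because of a cancellation of signs. This estimate is the new
ingredient.

Several other ideas are borrowed. Transfers by homotopy actions and the
multiplicative hyperbolic form come from the work of Bartels and L\"uck on the
Farrell--Jones conjecture \cite{BL}. Non-unitary deformations were used by
Lafforgue \cite{La}, and compact convex $\Gamma$-spaces by Higson \cite{Hi} and
Skandalis--Tu--Yu \cite{STY}. The sign cancellation is of the kind found in
supersymmetric spin chains \cite{YF}. The recent proof of the Bass conjecture
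\cite{OA} treats the parallel question for idempotents. Its use of long paths,
as I recall it, prompted their use here, but none of its results is needed.

We do not prove the conjectures of Mathai and Weinberger for groups without a
coarse embedding. Nor do we prove the conjecture of \cite{BP} for foliations
that are not covered by Theorem \ref{A}.

\medskip
The paper is arranged as follows. Section \ref{sec:rho} recalls the invariants.
Section \ref{sec:paths} constructs the complexes of paths, for an arbitrary
group. Section \ref{sec:alg} proves Theorem \ref{C}. Section \ref{sec:sign}
attaches a form to a leafwise homotopy equivalence, and Section
\ref{sec:proof} proves Theorem \ref{A}. Throughout, $\{a,b\}=ab+ba$.

\section{Foliated spaces and rho invariants}\label{sec:rho}

\subsection{Twisted eta invariants}

Foliated spaces are compact and metrizable \cite{MS}, and transverse measures
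are holonomy invariant Radon measures. Metrics, maps and homotopies are
leafwise smooth, with continuous leafwise derivatives. This is no restriction,
since continuous leafwise maps and homotopies can be smoothed in charts. The
leaves have uniformly bounded geometry.

Let $\sigma$ be the chirality operator on leafwise differential forms. It is
the Hodge star times a phase that depends only on the degree, and
$\sigma=\sigma^*=\sigma^{-1}$, $\sigma d\sigma=d^*$. The operator
$D=\sigma(d+d^*)$ is the sum of two equivalent copies of the odd signature
operator.

A \emph{twist} is a homomorphism $u:\Gamma\to U(\M)$, where $(\M,\tr)$ is a
II$_1$ factor with separable predual. Finite dimensional unitary
representations and the regular representation $\lambda$ give twists, by trace
preserving embeddings. The trivial twist is denoted by $\one$. Let $D_u$ be $D$
with coefficients in the flat bundle $\tV\times_uL^2(\M)$. It is affiliated
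with a semifinite von Neumann algebra. The trace $\tau$ of this algebra
integrates the traces of smoothing kernels over the diagonal \cite{Co}, and
$(1+D_u^2)^{-N}$ has finite trace for large $N$. For $t>0$ put
\[
\eta_t(D_u)=\frac1{\sqrt\pi}\int_t^\infty
\tau\big(D_ue^{-sD_u^2}\big)\frac{ds}{\sqrt s}.
\]

\begin{lemma}\label{local}
\begin{enumerate}
\item The number $\eta_t(D_u)$ depends on $u$ only through the function
$\tr\circ u$.
\item Let $D'$ be the sum of $D_u$ and a smooth self-adjoint bundle
endomorphism, let $A$ be a bundle endomorphism, and let $j\in\{0,1\}$. Twisting
by a further flat bundle changes $\tau(AD'^je^{-tD'^2})$ by $O(t^\infty)$ as
$t\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\hat\varphi$ has compact support. On the diagonal, the kernel of
$\varphi(D_u)$ is then a finite sum $\sum_gk(x,gx)\otimes u(g)$, where $k$ is
the kernel of $\varphi(D)$ on $\tV$. Such functions $\varphi$ are dense in the
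Schwartz space, which gives (1). For (2), write $x^je^{-tx^2}$ as the sum of a
function with Fourier transform supported in $[-\varepsilon,\varepsilon]$ and a
remainder that is $O(t^\infty)$ in the Schwartz space. If $\varepsilon$ is
below the injectivity radius, finite propagation speed shows that the first
term does not see the flat bundle.
\end{proof}

We can therefore define
\[
\rho_u(V)=\tfrac12\lim_{t\to0}\big(\eta_t(D_u)-\eta_t(D_\one)\big).
\]
If the leaves of $\tV$ are simply connected, $\rho_\lambda(V)$ is the eta
invariant of the monodromy covers minus that of the leaves. This is the
foliated rho invariant of \cite{BP}.

\subsection{Relative indices}

For projections $P,Q$ with $\tau$-compact difference, put
\[
i(P,Q)=\dim_\tau(\ran P\cap\ker Q)-\dim_\tau(\ker P\cap\ran Q).
\]
This index is additive, and it is invariant under norm continuous deformations
of such pairs. It equals $\tau(P-Q)$ when $P-Q$ is of trace class. For a
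self-adjoint operator $S$ write $P(S)=1_{[0,\infty)}(S)$ and
$k(S)=\dim_\tau\ker S$.

We use the formula of Carey and Phillips \cite[Section 8]{CP}. Suppose that
$e^{-t(D^0)^2}$ has finite trace for all $t>0$, and that $D^1=D^0+A$ with $A$
bounded and self-adjoint. Then
\begin{equation}\label{CP}
\begin{split}
2\,i(P(D^1),P(D^0))={}&2\sqrt{t/\pi}\int_0^1
\tau\big(Ae^{-t(D^0+sA)^2}\big)ds\\
&+\eta_t(D^1)-\eta_t(D^0)+k(D^1)-k(D^0).
\end{split}
\end{equation}

\subsection{Leafwise homotopies}

A leafwise homotopy equivalence $f:V'\to V$ is a leafwise map that has an
inverse up to homotopies whose tracks lie in leaves. It induces a bijection on
leaves and local homeomorphisms on transversals \cite[Section 6]{BP}. It
\emph{preserves the measures} if these local homeomorphisms do.

Put $\tV'=f^*\tV$. The lift $\tilde f:\tV'\to\tV$ has an equivariant leafwise
homotopy inverse $\tilde f'$, and the homotopies have tracks of uniformly
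bounded length. Hence $\tilde f$ is a proper homotopy equivalence between
corresponding leaves. It \emph{preserves the orientations} if its degree on
each leaf is $1$.

\section{Hilbert complexes of paths}\label{sec:paths}

In this section $\Gamma$ is any countable group. Let $Z$ be a nonempty compact
convex subset of a locally convex space, on which $\Gamma$ acts by affine
homeomorphisms. Let $F\subset\Gamma$ be a finite symmetric set containing the
unit $e$.

\begin{proposition}\label{paths}
There are a constant $K$ and, for all large $n$, the following data: a finite
dimensional real chain complex $(C_n,d)$ with a homogeneous orthonormal basis;
a point $z_c\in Z$ for each basis vector $c$; chain maps $U_g$ for $g\in F^2$;
and maps $G$ and $H_{g,k}$ of degree one for $g,k\in F$. They have these
properties.
\begin{enumerate}
\item The homology of $C_n$ is $\RR$, in degree zero, and each $U_g$ induces
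the identity on it.
\item $U_e=1-\{d,G\}$ and $U_gU_k=U_{gk}+\{d,H_{g,k}\}$. The norms of $U_g$,
$G$ and $H_{g,k}$ are at most $K$.
\item Let a continuous affine function $\alpha:Z\to\RR$ act by
$c\mapsto\alpha(z_c)c$. Then, as $n\to\infty$,
\[
\|[d,\alpha]\|\to0,\qquad\|U_g\alpha-(\alpha\circ g^{-1})U_g\|\to0.
\]
\end{enumerate}
\end{proposition}

No bound on $\|d\|$ is asserted. The proof occupies the rest of this section.
Implied constants may depend on $F$ and $\alpha$, but not on $n$.

\subsection{Words}

We use two kinds of letters:
\begin{itemize}
\item $x_g$ for $g\in F^2\setminus\{e\}$, of degree $0$, weight $1$ and label
$g$;
\item $y_{g,k}$ for $g,k\in F\setminus\{e\}$, of degree $1$, weight $2$ and
label $gk$.
\end{itemize}
The degree $|a|$ and the weight $\wt(a)$ of a word $a$ are additive. Its label
$\bar a\in\Gamma$ is multiplicative. Let $x_e$ be the empty word, and put
$y_{g,k}=0$ if $g=e$ or $k=e$. Let $\mathsf A$ be the free real algebra on the
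letters, with the words as an orthonormal basis. Let $\partial$ be the odd
derivation with
\[
\partial x_g=0,\qquad\partial y_{g,k}=x_gx_k-x_{gk}.
\]

Fix a letter $y=y_{g,k}$, a word $p\in\{x_gx_k,\,x_{gk}\}$ and a bounded
function $\varphi:\Gamma\to\RR$. Define
\[
\partial^{y,p}_\varphi(w)=\sum_{w=aya'}(-1)^{|a|}\varphi(\bar a)\,apa'.
\]
Thus $\partial$ is a signed sum of the finitely many operators
$\partial_1^{y,p}$.

\begin{lemma}\label{cancel}
On the span of the words with at most $n$ letters,
$\|\partial^{y,p}_\varphi\|\le3\sqrt{n+1}\,\|\varphi\|_\infty$.
\end{lemma}

\begin{proof}
Write $Q=\partial^{y,p}_\varphi$. Its adjoint replaces an occurrence of $p$ by
$y$, with the same rule for the coefficient. If $p$ is empty, every gap counts
as an occurrence. Each term of $(Q^*Q+QQ^*)w$ consists of two successive
replacements.

Consider the terms in which a nonempty word separates the second replacement
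from the block produced by the first. They come from factorizations
$w=aya'pa''$ or $w=apa'ya''$ with $a'$ nonempty. Each such factorization
contributes once to $Q^*Q$ and once to $QQ^*$, with the same resulting word.
The values of $\varphi$ agree, because $\bar y=\bar p$. The signs are opposite,
because $y$ is odd and $p$ is even. So these terms cancel.

There are at most $n+1$ choices for the first replacement. For each of them, at
most five terms remain in $Q^*Q$ and at most three in $QQ^*$. Hence the
symmetric matrix of $Q^*Q+QQ^*$, compressed to words with at most $n$ letters,
has absolute column sums at most $8(n+1)\|\varphi\|_\infty^2$. Schur's test and
the inequality $Q^*Q\le Q^*Q+QQ^*$ finish the proof.
\end{proof}

\subsection{A contractible complex}

Let $\mathsf P$ be the free left $\mathsf A$-module on symbols $o$, $\hat x_g$,
$\hat y_{g,k}$, with one hatted symbol for each letter. Their degrees are
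$0,1,2$ respectively, and so are their weights. Put $\hat x_e=0$ and
\[
d'o=0,\qquad d'\hat x_g=(x_g-1)o,\qquad
d'\hat y_{g,k}=y_{g,k}o-x_g\hat x_k-\hat x_g+\hat x_{gk}.
\]
For a word $a$ and a symbol $\mu$, set
$\partial(a\mu)=(\partial a)\mu$ and $d'(a\mu)=(-1)^{|a|}a\,d'\mu$. Put
$d=\partial+d'$. Then $d^2=0$, as one checks on the symbols, and $d$ does not
increase the weight. Left multiplication $L_v$ by a letter satisfies
\[
[d,L_{x_g}]=0,\qquad\{d,L_{y_{g,k}}\}=L_{x_g}L_{x_k}-L_{x_{gk}}.
\]
Let $C_n\subset\mathsf P$ be the subcomplex of weight at most $n$.

Define $\kappa(avo)=(-1)^{|a|}a\hat v$ for each letter $v$, and let $\kappa$
vanish on $o$ and on all $a\hat v$. The map $\kappa$ preserves the weight. A
direct computation shows that $R=1-\{d,\kappa\}$ is given by
\begin{align*}
R(o)&=o,& R(ax_go)&=ao,\\
R(a\hat x_g)&=(-1)^{|a|}\kappa(ao),& R(a\hat y_{g,k})&=0,
\end{align*}
\[
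R(ay_{g,k}o)=
\begin{cases}
a\hat x_g&\text{if }gk\ne e,\\
a\hat x_g+(-1)^{|a|}\kappa(ao)&\text{if }gk=e.
\end{cases}
\]
So $R$ lowers every positive weight, by one or two. Thus $R^n$ maps $C_n$ onto
$\RR o$, and it is homotopic to the identity. The functional $\epsilon$ that
equals $1$ on every basis element of degree zero is a chain map. It follows
that $\epsilon$ identifies the homology of $C_n$ with $\RR$. Note that
$\epsilon L_{x_g}=\epsilon$.

\subsection{Norms and barycentres}

Put $m=\lfloor n^{2/3}\rfloor$ and $\omega(j)=2^{\max(0,\,n-m-j)}$. We declare
the elements $a\mu$ of $C_n$ to be orthogonal, with
\[
\|a\mu\|=\omega(\wt(a\mu))^{|\mu|}.
\]
Their normalizations are the required basis. Fix $z_0\in Z$. For
$c=v_1\cdots v_r\mu$, let $g_j$ be the label of $v_1\cdots v_j$, with $g_0=e$,
and define
\[
z_c=\frac1n\sum_{j=1}^r\wt(v_j)\,g_jz_0
+\Big(1-\frac{\wt(v_1\cdots v_r)}n\Big)g_rz_0.
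\]

Each of $d'$, $\kappa$, $R$ and $L_v$ has a bounded number of nonzero matrix
entries in every row and column. The same holds for their commutators with
diagonal operators. The norm of such a matrix is at most a constant times its
largest entry. We now estimate the three kinds of operators that occur.

\emph{The beginning of the path.} On $C_{n-2}\subset C_n$ the entries of $L_v$
are bounded. Also $\alpha(z_{x_gc})=\alpha(gz_c)+O(1/n)$. Hence, on this
subspace,
\begin{equation}\label{begin}
\|L_v\|=O(1),\qquad
\|L_{x_g}\alpha-(\alpha\circ g^{-1})L_{x_g}\|=O(1/n).
\end{equation}

\emph{The end of the path.} Let $c$ have weight $j$, and suppose that $c'$
occurs in $d'c$, $\kappa c$ or $Rc$. Only the last two letters and the symbol
are affected, so
\[
|\alpha(z_c)-\alpha(z_{c'})|=O\big((n-j+1)/n\big).
\]
The map $d'$ lowers the degree of the symbol, so its entries on $c$ are
$O(1/\omega(j))$. Since $(n-j+1)/\omega(j)=O(m)$, we get
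\begin{equation}\label{end}
\|d'\|=O(1),\qquad\|[d',\alpha]\|=O(m/n).
\end{equation}
On weights at least $n-m+2$, the maps $\kappa$ and $R$ involve only weights
where $\omega=1$. There they are bounded, and $\|[R,\alpha]\|=O(m/n)$.

\emph{The middle of the path.} Suppose that $c'$ is obtained from
$c=aya'\mu$ by replacing $y$ by $p$. The labels of all later initial segments
are unchanged. Therefore
\[
n\big(\alpha(z_{c'})-\alpha(z_c)\big)
=\varphi(\bar a)+\varphi'(\overline{aya'}),
\]
where $\varphi$ and $\varphi'$ depend only on $y$, $p$, $\alpha$ and are
bounded by $4\|\alpha\|_\infty$. The replacement lowers the weight by a fixed
amount, at most two. So normalizing the basis only multiplies
$\partial^{y,p}_\varphi$ by a bounded diagonal operator. Consequently
$n[\partial,\alpha]$ is a sum of boundedly many operators
$\partial_\varphi^{y,p}$, each composed with a bounded diagonal operator. Lemma
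\ref{cancel} gives
\begin{equation}\label{middle}
\|[\partial,\alpha]\|=O(n^{-1/2}).
\end{equation}
Together, \eqref{end} and \eqref{middle} give $\|[d,\alpha]\|\to0$.

\subsection{The homotopy action}

Choose a function $\chi$ of the weight, with values in $[0,1]$ and Lipschitz
constant at most $2/m$, such that $\chi(j)=0$ for $j\le n-m+2$ and $\chi(j)=1$
for $j\ge n-3$. Lemma \ref{cancel} and \eqref{end} show that
$\|[d,\chi]\|=O(\sqrt n/m)\to0$. The range of $[d,\chi]$ lies in weights where
$\omega=1$. Consider the chain map
\[
\Psi=1-\{d,\kappa\chi\}=1-\chi+R\chi+\kappa[d,\chi].
\]
By the estimates above, $\Psi$ is uniformly bounded and
$\|[\Psi,\alpha]\|\to0$. It does not increase the weight, and it equals $R$ in
weights $n$ and $n-1$. Hence $\Psi^2C_n\subset C_{n-2}$. Now set
\[
U_g=L_{x_g}\Psi^2,\qquad G=\kappa\chi(1+\Psi),\qquad
H_{g,k}=L_{y_{g,k}}\Psi^2-L_{x_g}GL_{x_k}\Psi^2.
\]
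These operators preserve $C_n$ and are uniformly bounded. We have
$\Psi^2=1-\{d,G\}$, and therefore
\[
\{d,H_{g,k}\}=(L_{x_g}L_{x_k}-L_{x_{gk}})\Psi^2
-L_{x_g}(1-\Psi^2)L_{x_k}\Psi^2=U_gU_k-U_{gk}.
\]
Finally, $\epsilon U_g=\epsilon$, and \eqref{begin} gives the second limit in
(3). This proves Proposition \ref{paths}.\qed

\section{Algebraic classes and the Baum--Connes map}\label{sec:alg}

\subsection{Homotopies parametrized by a convex space}

We keep $\Gamma$ and $Z$ as in Section \ref{sec:paths}.

\begin{proposition}\label{transfer}
Let $B$ be a unital $\Gamma$-$C^*$-algebra, and let $h$ be a self-adjoint
invertible element of the ring $M_l\big(C([0,1]\times Z,B)[\Gamma]\big)$.
Suppose that its restrictions $h_0$ and $h_1$ to $t=0,1$ are independent of
$z\in Z$. Then $P(h_0)$ and $P(h_1)$ have the same class in
$K_0(B\rtimes\Gamma)$.
\end{proposition}

\begin{proof}
Choose $F$ containing the supports of $h$ and $h^{-1}$, and apply Proposition
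\ref{paths}. Below, $o(1)$ refers to the operator norm as $n\to\infty$.

\emph{Step 1: a self-dual complex.}
Let $\mathcal H_n=\End(C_n)\otimes\CC$, with the Hilbert--Schmidt inner product
and the differential
\[
bX=e^{i\pi/4}\big(dX-(-1)^{|X|}Xd\big).
\]
Define a hermitian form by $\str(\bar XY)$ for even $X$, and by
$i\str(\bar XY)$ for odd $X$. Here $\str$ is the supertrace and the bar is
complex conjugation. The form is represented by a self-adjoint unitary $J$,
which sends each matrix unit $E_{cc'}$ to a multiple of $E_{c'c}$. Write
$A^\dagger=JA^*J$. Put $V_g(X)=U_gXU_{g^{-1}}$. Since the supertrace vanishes
on graded commutators,
\[
b^\dagger=-b,\qquad V_g^\dagger=V_{g^{-1}}.
\]
Moreover, $V_e-1$ and $V_gV_k-V_{gk}$ for $g,k\in F$ have the form $\{b,Q\}$
with $Q$ uniformly bounded. Indeed, one applies Proposition \ref{paths}(2) to
the left and right factors in turn.

Let functions on $Z$ act on $E_{cc'}$ by their value at $(z_c+z_{c'})/2$. They
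commute with $J$. An affine function acts as
$X\mapsto(\alpha X+X\alpha)/2$. So for every polynomial $p$ in continuous
affine functions,
\begin{equation}\label{poly}
[b,p]=o(1),\qquad V_gp=(p\circ g^{-1})V_g+o(1).
\end{equation}

\emph{Step 2: transfer of the form.}
Call $a=\sum a_gg$ \emph{polynomial} if each $a_g$ is a polynomial on $Z$ with
coefficients in $M_l(C([0,1],B))$. Put $\|a\|_1=\sum\|a_g\|$. For $a$ supported
in $F^2$, define
\[
\Phi(a)=\sum_ga_g(z)\,(g\otimes V_g)\in
M_l\big(C([0,1],B)\rtimes\Gamma\big)\otimes\End(\mathcal H_n).
\]
After enlarging $K$, we have $\|\Phi(a)\|\le K\|a\|_1$ for all $a$ and $n$. For
fixed polynomial elements $a,a'$ supported in $F$, \eqref{poly} gives
\begin{gather*}
[b,\Phi(a)]=o(1),\qquad\Phi(a)^\dagger=\Phi(a^*)+o(1),\\
\Phi(a)\Phi(a')=\Phi(aa')+\{b,Q\}+o(1),
\end{gather*}
with $Q$ uniformly bounded.

By the Stone--Weierstrass theorem, we can choose such elements $a=a^*$ and
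$a'$ with
\[
\|aa'-1\|_1\le\frac1{4K},\qquad\|a'a-1\|_1\le\frac1{4K},
\]
and with $a=h$ at $t=0,1$. Put $A=\Phi(a)$ and $A'=\Phi(a')$. There are
uniformly bounded $Q_1,Q_2$ such that $A'A+\{b,Q_1\}$ and $AA'+\{b,Q_2\}$ are
within $\frac14+o(1)$ of $1$. For $s>0$ consider
\[
\delta=\begin{pmatrix}b&0\\sA&-b\end{pmatrix},\qquad
\kappa=\begin{pmatrix}Q_1&s^{-1}A'\\0&-Q_2\end{pmatrix}.
\]
Then $\delta^2=o(1)$ and
\[
\{\delta,\kappa\}=
\begin{pmatrix}A'A+\{b,Q_1\}&s^{-1}[b,A']\\
s(AQ_1-Q_2A)&AA'+\{b,Q_2\}\end{pmatrix}.
\]
Fix $s$, independent of $n$, so small that the lower left entry has norm at
most $\frac14$. For large $n$, in any faithful representation,
\[
\tfrac13\|\xi\|^2\le|\langle\{\delta,\kappa\}\xi,\xi\rangle|
\le\|\kappa\|\,\|\xi\|\,\big(\|\delta\xi\|+\|\delta^*\xi\|\big).
\]
Since $(\delta+\delta^*)^2=\delta\delta^*+\delta^*\delta+o(1)$, the operator
$\delta+\delta^*$ has a uniformly bounded inverse.

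Put $\mathcal D=b+b^*$ and $S=\frac12(JA+A^*J)$. Conjugation by $\diag(1,J)$
takes $\delta+\delta^*$ to
\[
\begin{pmatrix}\mathcal D&sS\\sS&\mathcal D\end{pmatrix}+o(1).
\]
Hence $\mathcal D+sS$ is invertible for large $n$. (This passage from a cone to
an invertible operator follows \cite{HR1}.) Fix such an $n$. The positive
projections of $\mathcal D+sS$ at $t=0$ and $t=1$ then have the same class.

\emph{Step 3: the endpoints.}
At $t\in\{0,1\}$ we have $S=J\Phi(h_t)$. If we use $h_t^{-1}$ in place of $a'$,
there are no error terms. We may assume that $s$ was chosen small enough for
this choice too. Replacing $b$ by $rb$ and $Q_i$ by $Q_i/r$ shows that
$r\mathcal D+sS$ is invertible for all $r\ge1$.

Let $\Pi$ be the projection onto $\ker\mathcal D$. This kernel is the line
spanned by the harmonic projection of $C_n$. On it $J=1$, and
$\Pi V_g\Pi=\Pi$. So $\Pi S\Pi=h_t$. For large $r$, taking the Schur complement
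gives
\[
[P(r\mathcal D+sS)]=l\,[1_{(0,\infty)}(\mathcal D)]+[P(h_t)].
\]
The first summand does not depend on $t$, which proves the proposition.
\end{proof}

From now on $Z$ is metrizable and the $\Gamma$-algebras are separable.

\begin{proposition}\label{kk}
Suppose that $\xi\in KK^\Gamma(B,B')$ has image zero in
$KK^\Gamma(B,C(Z,B'))$. Then
$\xi_*:K_0(B\rtimes\Gamma)\to K_0(B'\rtimes\Gamma)$ vanishes on algebraic
classes.
\end{proposition}

\begin{proof}
Put $B_1=\mathcal K(\ell^2\Gamma)\otimes B$ and
$\mathcal K=\mathcal K(\ell^2(\Gamma\times\mathbb N))$. Let $qB_1$ be the
kernel of the fold map $B_1*B_1\to B_1$, and let $\pi:qB_1\to B_1$ be the
restriction of $\mathrm{id}*0$. By Meyer's theorem \cite{Me},
$KK^\Gamma(B,B')$ is naturally the set of homotopy classes of equivariant
homomorphisms $\varphi:qB_1\to\mathcal K\otimes B'$. Up to the Morita
identifications, the homomorphism corresponding to $\xi$ has class
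$\xi\circ\pi$.

We first lift algebraic classes to $qB_1$. The action on
$\mathcal K(\ell^2\Gamma)$ is implemented by unitaries. So $B_1[\Gamma]$ is
unchanged if we make that action trivial. A corner embedding therefore carries
a form over $B$ to a form $h$ over $B_1$ with the Morita equivalent class. Let
$i_0,i_1$ be the two inclusions of $B_1$ into $B_1*B_1$. Put
\[
w=\begin{pmatrix}1&h^{-1}/2\\1&-h^{-1}/2\end{pmatrix},\qquad
h'=i_0(w)^*\big(i_0(h)\oplus-i_1(h)\big)\,i_0(w).
\]
The matrix $w$ is invertible, and
$w^*(h\oplus-h)w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. So
$h'$ is a form over $qB_1$. Since $\pi(h')=w^*(h\oplus-h_\infty)w$, we have
$\pi_*[h']=[h]$.

By hypothesis, $\varphi$ becomes null-homotopic as a homomorphism into
$C(Z,\mathcal K\otimes B')$. Applied to $h'$, the null-homotopy joins
$\varphi(h')$ to its scalar part as in Proposition \ref{transfer}, with
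coefficient algebra $(\mathcal K\otimes B')^+$. The unitization sequence splits
equivariantly, so we conclude that $\xi_*[h]=\varphi_*[h']=0$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

We recall two published results.

Meyer and Nest \cite{MN} construct a morphism $\mathbb P\to\CC$ in $KK^\Gamma$,
with cone $\CC\to\mathbb N_\Gamma$, that has the following properties.
\begin{itemize}
\item[(MN1)] The maximal Baum--Connes map for $B$ is the induced map
$K_*((B\otimes\mathbb P)\rtimes\Gamma)\to K_*(B\rtimes\Gamma)$. Thus its image
is the kernel of the map to
$K_*((B\otimes\mathbb N_\Gamma)\rtimes\Gamma)$.
\item[(MN2)] Two elements of $KK^\Gamma(B,B')$ with the same image in
$RKK^\Gamma(\underline E\Gamma;B,B')$ agree after composition with
$B\otimes\mathbb P\to B$. In particular, they agree on the image of the
Baum--Connes map.
\end{itemize}

If $\Gamma$ coarsely embeds into Hilbert space, there is a compact metrizable
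$\Gamma$-space whose transformation groupoid has a proper continuous function
of negative type. The same then holds for its space $Z$ of probability measures
\cite[Section 6]{STY}. By Tu's theorem \cite{Tu}, the groupoid $Z\rtimes\Gamma$
has $\gamma=1$. In the language of \cite{MN}, this gives
$C(Z)\otimes\mathbb N_\Gamma\cong0$ in $KK^\Gamma$.

Proposition \ref{kk} therefore applies to the morphism
$B\to B\otimes\mathbb N_\Gamma$. Theorem \ref{C} follows from (MN1).\qed

\section{The signature operator and leafwise homotopies}\label{sec:sign}

Let $f:V'\to V$ be as in Theorem \ref{A}. This section uses no assumption on
$\Gamma$. The smoothed pull-back below is that of Hilsum and Skandalis
\cite{HS}, and Lemma \ref{split} is an analogue of a result of Piazza and
Schick \cite{PS}.

\subsection{Operators of finite propagation}

Put $X=\tV\sqcup\tV'$. For a leaf $L$ of $V$, with corresponding leaf $L'$ of
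$V'$, let $X_L\subset X$ be the preimage of $L\sqcup L'$. Distances between
points of corresponding leaves of $\tV$ and $\tV'$ are measured using
$\tilde f$. Let $E$ and $E'$ be the spaces of leafwise forms on $\tV$ and
$\tV'$. We work on
\[
\mathbf E=E\oplus E'\oplus E\oplus E,
\]
regarded as the sections of one bundle over $X$.

Let $\cR$ be the $*$-algebra of $\Gamma$-invariant Borel families of operators
on the $X_L$ that have uniformly finite propagation and finite order. Finite
order means that, for some $j$ and all $s$, they are uniformly bounded from
$H^s$ to $H^{s-j}$. Let $\cI$ be the ideal of elements of order $-\infty$, and
write $\equiv$ for congruence modulo $\cI$. We use the same notation for
operators between the summands. For a twist $u$, an element $A\in\cR$ acts on
equivariant $L^2(\M)$-valued forms. This gives a $*$-homomorphism
$A\mapsto A_u$ that preserves orders.

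For $\beta\in\RR$, choose a real even smooth function equal to $|x|^\beta$ near
infinity. Modify it by a Schwartz function so that its Fourier transform has
compact support. Its value on $D$ is an element
$\langle D\rangle^\beta\in\cR$, which is a function of the Laplacian. These
elements obey the laws of exponents modulo $\cI$. On both $E$ and $E'$ put
\[
q=d^*\langle D\rangle^{-2},\qquad\psi=1-\{d,q\}\in\cI.
\]
Define
\[
\sT=\tilde f^*\psi:E\to E',\qquad\sT^\dagger=\sigma\sT^*\sigma.
\]

By the local Sobolev inequalities, pull-back by $\tilde f$ or $\tilde f'$ has
finite propagation and is uniformly continuous on $H^\infty$. The same holds
for integration along the homotopies. So $\sT$ and $\sT^\dagger$ are chain maps
in $\cI$. Since $\tilde f$ has degree one, pull-back preserves
$\int\bar\alpha\wedge\beta$. Hence
\begin{equation}\label{degree}
\sT^\dagger\sT=\psi^2.
\end{equation}

The chain map $\sT'=\tilde f'^*\psi$ is a homotopy inverse of $\sT$, with
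homotopies in $\cR$. To see this, write $\tilde f^*\tilde f'^*-1=\{d,I\}$,
where $I$ is integration along the homotopy. Then
\[
\sT\sT'-1=\{d,\;I\psi-\tilde f^*q\tilde f'^*\psi-q\},
\]
and the other composite is treated in the same way. By \eqref{degree},
$\sT^\dagger$ is also a chain equivalence over $\cR$.

\subsection{The form of a homotopy equivalence}

On $\mathbf E$ put $\delta_0=\diag(-d,d,d,-d)$ and
\[
N=\begin{pmatrix}0&0&0&0\\ \sT&0&0&0\\ \psi&0&0&0\\
0&\sT^\dagger&-\psi&0\end{pmatrix},\qquad
\Theta=\begin{pmatrix}0&0&0&\sigma\\0&\sigma&0&0\\0&0&-\sigma&0\\
\sigma&0&0&0\end{pmatrix}.
\]
Then $\{\delta_0,N\}=0$, and $N^2=0$ by \eqref{degree}. So $\delta=\delta_0+N$
has square zero. Call $A$ \emph{self-dual} if $\Theta A$ is self-adjoint. The
operators $\delta_0$, $N$ and their adjoints are self-dual.

Let $\bD=\Theta(\delta_0+\delta_0^*)$. On the two outer summands it is
unitarily equivalent to $D\oplus-D$. On the two inner summands it is
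$D'\oplus-D$, where $D'$ is the operator of $V'$. Therefore
\begin{equation}\label{difference}
\rho_u(V')-\rho_u(V)
=\tfrac12\lim_{t\to0}\big(\eta_t(\bD_u)-\eta_t(\bD_\one)\big).
\end{equation}
Put $\bF=\bD\langle\bD\rangle^{-1}$, a bounded pseudolocal operator.

\begin{lemma}\label{form}
There is a self-adjoint element $h\in GL_2(\cR)$ with
$h\equiv h^{-1}\equiv\bF\oplus\bF$.
\end{lemma}

\begin{proof}
The complex $(\mathbf E,\delta)$ has the cone of $\sT^\dagger$ as a subcomplex,
and the quotient is the cone of $\psi$. Both cones are contractible over $\cR$.
So there is $\kappa_0\in\cR$ with $\{\delta,\kappa_0\}=1$.

Let $q_0=\delta_0^*\langle\bD\rangle^{-2}$. The element $r=1-\{\delta,q_0\}$
lies in $\cI$ and commutes with $\delta$. Thus $\kappa=q_0+\kappa_0r$ is a
contraction with $\kappa\equiv q_0$. Averaging it with $\Theta\kappa^*\Theta$
makes it self-dual. Replacing it by $\kappa\delta\kappa$ preserves these
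properties and gives $\kappa^2=0$, because the square of a contraction commutes
with $\delta$. Now $(\delta+\kappa)^2=1$. Hence $S=\Theta(\delta+\kappa)$ is
self-adjoint and invertible in $\cR$.

It remains to reduce the order to zero. Put
\[
\Pi_1=\delta_0^*\delta_0\langle\bD\rangle^{-2},\qquad
\Pi_2=\delta_0\delta_0^*\langle\bD\rangle^{-2},\qquad
w_\pm=\langle\bD\rangle^{\pm1/2}\Pi_1+\langle\bD\rangle^{\mp1/2}\Pi_2.
\]
Modulo $\cI$, the $\Pi_j$ are complementary projections that commute with
$\bD$, and
\[
w_+w_-\equiv1,\qquad
S\equiv\bD\Pi_1+\bD\langle\bD\rangle^{-2}\Pi_2\equiv w_+\bF w_+.
\]
The matrix
\[
W=\begin{pmatrix}1&w_-\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\-w_+&1\end{pmatrix}
\begin{pmatrix}1&w_-\\0&1\end{pmatrix}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}
\]
is invertible over $\cR$, and $W\equiv w_-\oplus w_+$. Take
$h=W^*(S\oplus S^{-1})W$.
\end{proof}

\begin{lemma}\label{split}
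For every twist $u$,
\[
i\big(P(h_u),\,P(\bD_u)\oplus P(\bD_u)\big)=-k(\bD_u).
\]
\end{lemma}

\begin{proof}
We work in the twisted von Neumann algebra and omit the index $u$. Let
$\mathcal J$ be the set of its elements that are bounded from $H^{-s}$ to $H^s$
for all $s$, with no condition on propagation. These elements are
$\tau$-compact. Put
\[
A=\Theta(N+N^*)\in\mathcal J,\qquad\bD(s)=\bD+sA.
\]
For $s\ne0$, the differential $\delta_0+sN$ is conjugate to $\delta$ by
$\diag(1,s,s,s^2)$. So it has a bounded contraction. Since $\bD(s)^2$ is its
Laplacian, $\bD(s)$ is invertible. Duhamel's formula for the wave operators
gives $\varphi(\bD(s))-\varphi(\bD)\in\mathcal J$ for every smooth symbol
$\varphi$.

Define $\hat\kappa=\delta^*\bD(1)^{-2}$. Define $\hat w_\pm$ like $w_\pm$, but
using $\delta$ and the true powers of $|\bD(1)|$. These operators agree with
$\kappa$ and $w_\pm$ modulo $\mathcal J$. Join the two triples by a segment,
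and at each point of it perform the construction of Lemma \ref{form}, starting
with the replacement $\kappa\mapsto\kappa\delta\kappa$. This gives a norm
continuous path of invertible self-adjoint operators, constant modulo
$\mathcal J$, from $h$ to $\sign\bD(1)\oplus\sign\bD(1)$. So it suffices to
prove that
\[
i\big(P(\bD(s)),P(\bD)\big)=-k(\bD)/2\qquad(s>0).
\]
The left side does not depend on $s>0$.

Let $\Pi$ be the projection onto $\ker\bD$. The differential $\Pi N\Pi$ is the
one induced by $N$ on reduced $L^2$-cohomology. It is split exact, because
$\psi$ induces the identity and $\sT$, $\sT^\dagger$ induce mutually inverse
isomorphisms. Hence $\bar A=\Pi A\Pi$ is invertible on $\ran\Pi$. Conjugation
by $\diag(1,-1,-1,1)$ changes its sign. So its positive and negative spectral
projections both have trace $k(\bD)/2$.

For $\varepsilon>0$ put
\[
Q=1_{(-\infty,-\varepsilon)}(\bD)+1_{(-\infty,0)}(\bar A).
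\]
Let $\xi=\xi_-+\xi_0$ be a vector of $H^\infty\cap\ran Q$, decomposed according
to the two summands. With $c=\|\bar A^{-1}\|^{-1}$,
\[
\langle\bD(s)\xi,\xi\rangle\le-(\varepsilon-s\|A\|)\|\xi_-\|^2
+2s\|A\|\,\|\xi_-\|\,\|\xi_0\|-sc\|\xi_0\|^2.
\]
This is negative for small $s>0$ and $\xi\ne0$. On the other hand, every
$\xi\in\ran Q\cap\ran P(\bD(s))$ lies in $H^\infty$. Indeed
$\xi=\sign(\bD(s))\xi$, and modulo $H^\infty$ this equals $\bF\xi$ and hence
$-\xi$. So the intersection is zero, and $i(1-P(\bD(s)),Q)\ge0$. By additivity,
\[
i\big(P(\bD(s)),P(\bD)\big)\le-k(\bD)/2+\tau\big(1_{[-\varepsilon,0)}(\bD)\big).
\]
The last term tends to zero with $\varepsilon$. The same argument applied to
$-\bD$ and $-A$ gives the opposite inequality.
\end{proof}

\section{Proof of the homotopy invariance}\label{sec:proof}

The proof of Theorem \ref{A} has three steps:
\begin{itemize}
\item the class of $h$ lies, at least rationally, in the image of a
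Baum--Connes map;
\item a trivialization of the flat bundle of $u$ gives an index that vanishes
on this image;
\item comparison with the regular twist removes the local term in \eqref{CP}.
\end{itemize}

\subsection{The class of the form}

Choose a real function $c\in C_c(X)$ with $\sum_gg(c)^2=1$. For
$A\in M_2(\cR)$ of order zero, put
\[
j(A)=\sum_{g\in\Gamma}\big(cA\,g(c)\big)\,g.
\]
The sum is finite, and $j$ is a $*$-homomorphism. Let $B$ be the separable
$\Gamma$-$C^*$-algebra of bounded families of operators on the $X_L$ generated
by $C_0(X)$ and the translates of the coefficients of $j(h^{\pm1})$. Then
$j(h)+1-j(1)$ is a form over $B$. Let $x\in K_0(B\rtimes\Gamma)$ be its class.

Let $\mathcal N$ be the von Neumann algebra of all essentially bounded
measurable families on the $X_L$. Since $f$ preserves the measures,
$\mathcal N$ carries Connes' semifinite trace \cite{Co}, which restricts to the
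given traces over $\tV$ and $\tV'$. The algebra $B$ maps to $\mathcal N$, and
its $\Gamma$-action is implemented by the deck transformations
$\mathsf U_g\in\mathcal N$. By Lemma \ref{form}, $B$ commutes with $C_0(X)$
modulo $\tau$-compact operators. By finite propagation, it commutes exactly
with bounded Borel functions that are constant on each pair of corresponding
leaves of $\tV$ and $\tV'$.

\begin{lemma}\label{image}
After enlarging $B$ in case (c), a nonzero multiple of $x$ lies in the image of
the maximal Baum--Connes map for $B$.
\end{lemma}

\begin{proof}
In cases (a) and (b) this is Theorem \ref{C}.

In case (c), the fibres of $X\to T$ are the pairs of corresponding leaves, and
this map is a local homeomorphism on transversals. The fibrewise $L^2$-spaces
therefore form a full equivariant Hilbert $C(T)$-module $\mathcal H$. All the
operators constructed in Section \ref{sec:sign} are continuous families, and
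the smoothing ones are locally compact. We adjoin $\mathcal K(\mathcal H)$ to
$B$. This preserves the properties listed above.

Now $C_0(X)$ is central and acts nondegenerately in $B/\mathcal K(\mathcal H)$.
So this quotient is a proper $\Gamma$-algebra, and its Baum--Connes map is
bijective. The ideal $\mathcal K(\mathcal H)$ is equivariantly Morita
equivalent to $C(T)$. Both sides of the maximal Baum--Connes map have
compatible six-term sequences \cite{CE}. By the five lemma, the map for $B$ is
rationally bijective.
\end{proof}

\subsection{Trivializing the flat bundle}

Fix a twist $u:\Gamma\to U(\M)$. The use of II$_1$ coefficients to trivialize
flat bundles is due to Antonini, Azzali and Skandalis \cite{AAS}.

\begin{lemma}
There is a norm continuous map $v_0:E\Gamma\to U(\M)$ with
$v_0(gy)=u(g)v_0(y)$.
\end{lemma}

\begin{proof}
The inclusion $U(\M)\to U_\infty(\M)$ is a weak equivalence, and the homotopy
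groups are $\RR$ in odd degrees and zero in even degrees \cite{Schr,Ri}. Thus
$BU(\M)$ is weakly equivalent to an infinite loop space with rational homotopy
groups, hence to $\prod_{j\ge1}K(\RR,2j)$. Real cohomology is dual to homology.
So a map from the CW complex $B\Gamma$ to this space is null-homotopic as soon
as it is so on every finite subcomplex.

For a finite complex $Y$, the Chern character identifies $K_0(C(Y)\otimes\M)$
with $H^{\mathrm{ev}}(Y;\RR)$. After thickening $Y$ to a manifold, it is
computed by Chern--Weil theory with the trace of $\M$ \cite{Sch}. For a flat
bundle it vanishes in positive degrees. Hence the principal bundle
$E\Gamma\times_uU(\M)$ has a section.
\end{proof}

Compose $v_0$ with a classifying map $X\to E\Gamma$. After a small equivariant
homotopy we obtain a leafwise smooth map $v:X\to U(\M)$ with
$v(gp)=u(g)v(p)$. For any second twist $w:\Gamma\to U(\M')$, multiplication by
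$v$ identifies the bundles twisted by $\one\otimes w$ and by $u\otimes w$.

\begin{proposition}\label{vanish}
For every twist $w$,
\[
i\big(v^*P(h_{u\otimes w})v,\;P(h_{\one\otimes w})\big)=0.
\]
\end{proposition}

\begin{proof}
We first find a compact metrizable $\Gamma$-space $T_1$ with torsion-free
isotropy, and an equivariant Borel map $\theta:X\to T_1$. This map will be
defined on almost every leaf and constant on pairs of corresponding leaves.

In case (a), take $T_1$ to be a point. In cases (b) and (c), let $T_0\subset T$
be the conull set of points with torsion-free isotropy. For each $g$ of prime
order $p_g$, choose a Borel map $k_g:T_0\to\ZZ/p_g$ with
$k_g(g\vartheta)=k_g(\vartheta)+1$. Let $T_1$ be the closure of the image of
the map
\[
T_0\to\prod_{g,\gamma}\ZZ/p_g,\qquad
\vartheta\mapsto\big(k_g(\gamma^{-1}\vartheta)\big)_{g,\gamma},
\]
where $\gamma$ runs through $\Gamma$ and the action is the shift in $\gamma$.
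On $T_1$, the element $g$ adds $1$ to the coordinate $(g,e)$, so it has no
fixed point. Let $\theta$ be the composite of this map with $X\to T$.

Let $Y$ be a locally compact second countable model of $\underline E\Gamma$.
The action on $Y\times T_1$ is free and proper. The classifying maps of
$Y\times T_1$ and of $X$ give two equivariant maps
$Y\times T_1\times X\to E\Gamma$, and these are equivariantly homotopic. Using
$v_0$, we obtain an equivariant continuous map
\[
\mathbf v:[0,1]\times Y\times T_1\times X\to U(\M).
\]
It is independent of the variable in $X$ at $t=0$, and it equals $v$ at $t=1$.
Let $v_{t,y}\in\mathcal N\bar\otimes\M$ be multiplication by the function
$p\mapsto\mathbf v(t,y,\theta(p),p)$, and put
\[
s_{t,y}(b)=v_{t,y}^*(b\otimes1)v_{t,y}\qquad(b\in B).
\]

Elements of $B$ are norm limits of compactly supported operators. On a compact
subset of $X$, the function $v_{t,y}$ is a uniform limit of sums of products of
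a continuous function, a function of $\theta$ and an element of $\M$. Hence
$s_{t,y}(b)$ is norm continuous in $(t,y)$, and it equals $b\otimes1$ modulo
$\tau$-compact operators. Moreover,
\[
\mathsf U_gs_{t,y}(b)\mathsf U_g^*=s_{t,gy}(gb),\qquad
s_{0,y}(b)=b\otimes1,\qquad s_{1,y}(b)=v^*(b\otimes1)v.
\]

Let $B'\subset B\oplus(\mathcal N\bar\otimes\M)$ be the separable
$\Gamma$-algebra generated by the pairs $(b,s_{t,y}(b))$. At $t=0$ and $t=1$ we
get equivariant homomorphisms $s_0,s_1:B\to B'$. They are homotopic over $Y$,
so they have the same image in $RKK^\Gamma(Y;B,B')$. By (MN2) and Lemma
\ref{image}, the class $s_{1*}x-s_{0*}x$ is torsion.

The two coordinates of $B'$ give two representations of $B'\rtimes\Gamma$ in
$\mathcal N\bar\otimes\M\bar\otimes\M'$. In both of them we let $g$ act by
$\mathsf U_g\otimes1\otimes w(g)$. They agree modulo $\tau$-compact operators.
The relative index of the second with respect to the first is therefore a
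homomorphism $I:K_0(B'\rtimes\Gamma)\to\RR$. Clearly $I(s_{0*}x)=0$, and so
$I(s_{1*}x)=0$.

It remains to identify this number. We have
$v^*(\mathsf U_g\otimes u(g))v=\mathsf U_g\otimes1$. So the two representations
of $B\rtimes\Gamma$ defined by $s_1$ are the one twisted by $\one\otimes w$ and
the conjugate by $v$ of the one twisted by $u\otimes w$. For any twist $u'$,
multiplication by $c$ embeds the equivariant forms isometrically as the range
of $j(1)$. This embedding preserves traces, commutes with $v$, and intertwines
$h_{u'}$ with $j(h)$. Hence $I(s_{1*}x)$ is the index in the statement.
\end{proof}

\subsection{End of the proof of Theorem \ref{A}}

Put $D^0=\bD_{\one\otimes w}$ and $D^1=v^*\bD_{u\otimes w}v$. Then $D^1=D^0+A$,
where $A$ is a bounded bundle endomorphism that does not depend on $w$.
Proposition \ref{vanish}, Lemma \ref{split} and additivity of the relative
index give
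\[
0=-k(D^1)+2\,i(P(D^1),P(D^0))+k(D^0).
\]
Substitute \eqref{CP}. The kernel terms cancel, and for every $t>0$ we obtain
\[
\eta_t(\bD_{u\otimes w})-\eta_t(\bD_{\one\otimes w})=-2\ell_t(w),
\]
where
\[
\ell_t(w)=\sqrt{t/\pi}\int_0^1
\tau\big(Ae^{-t(\bD_{\one\otimes w}+sA)^2}\big)\,ds.
\]

First take $w=\lambda$. The twists $u\otimes\lambda$ and $\one\otimes\lambda$
have the same trace function, namely the indicator function of $e$. So
$\ell_t(\lambda)=0$, by Lemma \ref{local}(1). By Lemma \ref{local}(2), applied
uniformly in $s$,
\[
\ell_t(\one)=\ell_t(\one)-\ell_t(\lambda)=O(t^\infty).
\]
Now take $w=\one$. We find that $\eta_t(\bD_u)-\eta_t(\bD_\one)\to0$ as
$t\to0$. By \eqref{difference}, $\rho_u(V')=\rho_u(V)$.

Finally, if the leaves of $\tV$ are simply connected, then so are those of
$\tV'$. The last assertion of the theorem is then the case $u=\lambda$.\qed

\end{document}
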